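# Asymptotic scaling in the classical two-dimensional Heisenberg and RP² models: a common zero-temperature law for the correlation length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reflection positivity and Ward identities are used to determine the low-temperature correlation length of the two-dimensional classical RP² model, alongside that of the Heisenberg model. For infinite-volume limits with free boundary conditions, we prove that nematic correlations decay exponentially at every inverse temperature $\beta$, and that $\log\xi=(4\pi+o(1))\beta$ as $\beta\to\infty$. This is the exponent of the Heisenberg model at inverse temperature $2\beta$, so $\mathbb Z_2$ vortices do not alter the leading asymptotic scaling. We also determine the correlation function throughout the pseudo-critical region: it approaches $(1-\log n/4\pi\beta)_+^6$ uniformly in the distance $n$. The best earlier bound for the RP² model was of the form $\exp(-c\log^2n)$.

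## I. Introduction

Two-dimensional spin models with a nonabelian symmetry are expected to be asymptotically free. Their stiffness should decrease logarithmically with distance and run out at a length exponential in the inverse temperature [1,2]. The perturbative calculation behind this picture sees only the local geometry of the spin space. It therefore cannot distinguish the Heisenberg model from the RP² model of nematic liquid crystals [3], although only the latter has stable vortices.

Burgelman, Devos, Vanhecke, Verstraete and Vanderstraeten compared the two models with tensor networks, reaching correlation lengths of about $10^3$ [4]. For the RP² model they found an abrupt crossover into a pseudo-critical region, and they left its zero-temperature asymptotics open. Here we prove that the nematic correlation length in this region is finite, and that it grows with exactly the exponent predicted by asymptotic freedom.

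Section II introduces the models, reviews earlier work and states the theorem. Section III describes the transfer-matrix tools, and Sec. IV treats the twisted free energy and the stiffness. Section V converts a bound on the stiffness into a bound on the correlation length. Section VI derives the joint flow of the stiffness and the order parameter, which completes the proof. We close in Sec. VII with what remains open. The technical lemmas are proved in two appendices.

## II. Models

Both models have unit vectors $s_x\in\mathbb R^3$ on the square lattice, with
$$\mathcal H=-\sum_{\langle xy\rangle}(s_x\cdot s_y)^p .$$
The Heisenberg model has $p=1$ and the RP² model has $p=2$. Up to a constant, the Boltzmann weight is $\exp(-\frac\rho2\sum|u_x-u_y|^2)$ with the following identifications.

| Model | $u$ | $\rho$ | $\lambda$ |
|---|---|---|---|
| Heisenberg | $s\in\mathbb R^3$ | $\beta$ | 2 |
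| RP² | $(ss^T-\frac13)/\sqrt2\in\mathbb R^5$ | $2\beta$ | 6 |

The variable $u$ ranges over an SO(3) orbit $\mathcal M$. The antisymmetric generators $L_1,L_2,L_3$ satisfy $\sum_cL_c^2=-\lambda$, and $\lambda|u|^2=2$. If $u$ has axis $e_3$, then $L_3u=0$ and $L_1u,L_2u$ form an orthonormal basis of the tangent plane.

Let $\langle\cdot\rangle$ be any limit point of the free-boundary Gibbs measures on the squares $[-n,n]^2$. Define
$$G(n)=\langle u_0\cdot u_{(0,n)}\rangle/|u|^2,\qquad \xi^{-1}=-\lim_{n\to\infty}n^{-1}\log G(n).$$

For the Heisenberg model, exponential decay at all temperatures has recently been proved [5,6]. The exponent $2\pi\beta$ is contained in OpenAI's construction of the continuum limit [7], which builds on its treatment of the O(4) model [8]. The mixing estimates in Refs. [5,7] rely on ferromagnetic correlation inequalities that are not available for RP².

Much less is known about the RP² model. Simulations have found no sign of asymptotic scaling [9] and have suggested a separate universality class [10]. Other authors have argued that the vortices are eventually irrelevant [11]. Tensor-network calculations favor a crossover over a transition [4,12]. The strongest rigorous result we know of is Oshikawa's bound $G(n)\le C_\beta\exp[-c_\beta\log^2(2+n)]$, and that paper lists exponential decay as an open problem [13].

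**Theorem.** *In both models the following hold, uniformly in the choice of limit point.*

*(a) For every $\beta>0$ the transfer matrix has a gap on the orthogonal complement of the SO(3) singlets, and $0\le G(n)\le e^{-n/\xi}$ with $\xi\le e^{C(1+\beta)}$.*

*(b) As $\beta\to\infty$, $\log\xi=(2\pi+o(1))\rho$. In particular,*
$$\xi_{\mathrm{RP}^2}=e^{(4\pi+o(1))\beta}.$$

*(c) As $\beta\to\infty$,*
$$\sup_{n\ge1}\Big|G(n)-\Big(1-\frac{\log n}{2\pi\rho}\Big)_+^{\lambda}\Big|\to0 .$$

We claim no novelty for (a) and (b) in the Heisenberg case.

The stiffness of a pinned cell, and its decrease through noncommuting rotations, are ideas from Refs. [7,8]. We reprove what we need of them. The general stiffness iteration of Ref. [7] gives twice the true exponent. To reach the true one we show that the stiffness about the local ordering axis stays negligible at all scales. This uses a local, sharp form of the sliding-scale infrared bound of Aizenman and Duminil-Copin [14]. We then obtain the gap from the current algebra, without correlation inequalities.

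## III. Methodology

This section collects the general tools. Lemmas 1–3 and the properties of the norm $N$ are proved in App. A.

The state $\langle\cdot\rangle$ is a Gibbs state, invariant under SO(3) and the symmetries of the square. Like each finite-volume measure, it is reflection positive in the two axes and the two diagonals [15]. Let $\theta$ be the reflection in row 0. Bounded local functions of the rows $y\ge0$, with the inner product $\langle\theta\bar F\,F'\rangle$, generate a Hilbert space. The constant function $\Omega$ is the fixed point of the transfer matrix.

**Lemma 1.** *The state is translation invariant. The transfer matrix $T$ (vertical shift) and the unitary $S$ (horizontal shift) satisfy $0\le T\le1$ and*
$$(1-T)^2\ge T(2-S-S^*).\tag{1}$$

Thus $G(n)=\int_0^1t^n\,d\nu(t)$ for a probability measure $\nu$. Hence $G$ is decreasing, $\xi$ exists, and $G(n)\le e^{-n/\xi}$.

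### A norm for rare events

A bound on $\xi$ requires control of all low-energy states, so we measure rare events in operator norm. A bounded local function $V$ of the rows $0,\dots,h$ defines an operator $\hat V$, which shifts $F$ up by $h$ and multiplies it by $V$. Other horizontal slabs are treated by translation. For $V\ge0$ put $N(V)=\|\hat V\|$.

The functional $N$ is monotone and subadditive, with $N(1)=1$, $\langle V\rangle\le N(V)$ and $\|\hat V\|\le N(|V|)$. It is submultiplicative over stacked slabs and does not increase when the slab is enlarged. Integrating out spins strictly inside the slab leaves $\hat V$ unchanged.

A *twist* assigns a vector $A_e\in\mathbb R^3$ to each bond $e=(x,y)$ and replaces $u_x\cdot u_y$ by $u_x\cdot e^{A_e\cdot L}u_y$. Let $\mathcal W(A)$ be the resulting change of the action, and $\mathcal J(A)$ its linear part. Norms of bond fields are $\ell^2$ norms.

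**Lemma 2.** *For finitely supported bond fields $A$ and $h$ in any slab,*
$$N(e^{\mathcal J(A)})\le e^{C\rho\|A\|^2},\qquad N(e^{\rho\sum h_e\cdot\nabla_eu})\le e^{C\rho\|h\|^2}.\tag{2}$$
*If $A$ is supported strictly inside the slab, then $N(e^{-\mathcal W(A)})\le1$.*

From now on $\rho$ is large and $\Lambda=2^{\lceil\log^2\rho\rceil}$. Fix a power of two $R_*\le e^{C\rho}$. Unless stated otherwise, $N$ refers to the slab $|y|\le R_*$. We use the following terms, always uniformly in positions and test functions.

- A statement holds *typically* if the indicator of its failure has $N\le e^{-c\sqrt\rho}$.
- A variable is *tame* if $N(|V|^q)\le\rho^{Cq}$ for $1\le q=O(\rho)$.
- The sign $\approx$ denotes equality up to an error that is typically $O(\Lambda^{-c})$.

Products, averages and conditional expectations of tame variables are tame. Suppose each member $V$ of a tame family is typically at most $a$. Then $N((V-a)_+)\le\rho^Ce^{-c\sqrt\rho}$, and this bound passes to averages and conditional expectations. By Markov's inequality these are typically at most $a+1/\Lambda$.

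This operation multiplies the exceptional weight by at most $\Lambda^C$. So does a union over a net of mesh $1/\Lambda$ in the unit vectors or frames. We use both operations without comment, at most $O(\log\rho)$ times in succession.

### Block averages

A *cell* is a square in $[-R_*/2,R_*/2]^2$ whose side $r$ is a power of two and whose corners lie in $r\mathbb Z^2$. It owns the sites of the half-open square, and the bonds leaving them upward and to the right. For a larger cell $B$, we write $\langle\cdot\rangle_B$ for the Gibbs average given the boundary spins of $B$, combined with a uniform choice of subcell.

Fix $\epsilon>0$. Cells of *level* $i$ have side $r_i$, where $r_0=1$ and $\log r_i=2\pi\rho i\epsilon+O(1)$. Let $X_i$ be the mean of $u$ over such a cell, conditionally averaged given its boundary. Nested cells make $X_i$ a martingale as $i$ decreases. For $B$ of level $i+1$, define the covariance matrix
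$$\Gamma_i=\epsilon^{-1}\operatorname{Var}_BX_i .$$

**Lemma 3.** *Typically, up to errors $o(1)$ as $\rho\to\infty$:*

*(a) $\Gamma_{i+1}\le\langle\Gamma_i\rangle_B$ as matrices, for $B$ of level $i+2$;*

*(b) $\operatorname{tr}\Gamma_0\le2$;*

*(c) $\langle|X_j-X_i|^4\rangle_B\le C(i-j)^2\epsilon^2$, for $B$ of level $i>j$;*

*(d) $X_i$ equals the mean of $u$ over its cell.*

## IV. Thermodynamic quantities

Let $F_b(A)$ be minus the logarithm of the twisted partition function of a cell $b$ with fixed boundary spins. Denote its first and second derivatives at $A=0$ by $J_b$ and $H_b$, and their sums over cells by $F,J,H$. Constant twists $A\in\mathbb R^3\otimes\mathbb R^2$ define the $6\times6$ *stiffness matrix* $M_b$:
$$H_b(A,A)=\rho r^2\,A\cdot M_bA .$$
Write $M^{cc'}$ for its $2\times2$ spatial blocks, and put
$$k_c(M)=\tfrac12\operatorname{tr}M^{cc},\qquad k=k_1+k_2+k_3 .$$

For $r=1$ we have $H_b(A,A)=\rho\sum_e(A_e\cdot Lu_x)\cdot(A_e\cdot Lu_y)$, so
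$$M_b\le1,\qquad k(M_b)\le2.\tag{3}$$
If $B$ has side $R$ and $\bar M=\langle M_b\rangle_B$, differentiation gives
$$A\cdot M_BA=A\cdot\bar MA-\frac{\operatorname{Var}_BJ(A)}{\rho R^2}.\tag{4}$$

Derivatives of $F_b$ of fixed order, evaluated on twists bounded by $1/r$, are tame. Indeed, they are polynomials in conditional moments of the derivatives of $\mathcal W$. The first of these derivatives is controlled by Eq. (2), and the others are bounded by $C\rho$. Equation (2) also controls the reweighting factor of a twist bounded by $s/r$ when $s\le1/\rho$. For such a twist, the second-order Taylor expansion of $F_b$ has remainder $s^3$ times a tame variable.

**Lemma 4.** *Let $A_1,\dots,A_n$, with $n\ge\Lambda$, be twists on disjoint sets of cells, each with $\sum_b(r\sup_b|A_j|)^2\le1$. Then typically*
$$\frac1n\sum_jJ(A_j)^2\le\frac1n\sum_jH(A_j,A_j)+\Lambda^{-1/4}.$$

*Proof.* Put $s=\Lambda^{-1/3}$. By Lemma 2, $N(e^{F(0)-F(s\sum\pm A_j)})\le1$. Averaging over the signs and applying Markov's inequality gives, typically,
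$$\sum_j\log\Big[\tfrac12\sum_\pm e^{F(0)-F(\pm sA_j)}\Big]\le\rho .$$
Each term equals $\frac{s^2}2[J(A_j)^2-H(A_j,A_j)]$ plus $s^3$ times a tame variable. Divide by $ns^2/2$. ∎

Call a cell of side $\Lambda r$ a *patch*. Lemma 4 shows that the average of $M_b$ over a patch is positive semidefinite, up to an error $\approx0$.

The next lemma is proved in App. B. Its first part is an inequality of Mermin–Wagner type [16]. Its second part is a version of the stiffness decrease of Refs. [7,8] that distinguishes the three axes.

**Lemma 5.** *Let $\log(R/r)=2\pi\rho\epsilon+O(1)$, with $\rho^{-1/2}\le\epsilon\le2$. Suppose the patch averages of $M_b$ are typically at most $\alpha$, where $\rho^{-20}\le\alpha\le5$. Write $k_c=k_c(\bar M)$. The following hold typically, in every orthonormal frame, up to a factor $1+o(1)$ in $\epsilon$ and additive errors $\approx0$.*

*(a) Let $O$ be a tame, rotation-equivariant function of the cell boundaries within one cell or one patch, and let $\bar O=\langle O\rangle_B$. For every unit vector $v$, with $L_c$ acting in the representation of $O$,*
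$$\operatorname{Var}_B(v\cdot O)\ge\frac\epsilon\alpha\sum_c(v\cdot L_c\bar O)^2,\qquad k_c\operatorname{Var}_B(v\cdot O)\ge\epsilon\,(v\cdot L_c\bar O)^2 .\tag{5}$$

*(b) The stiffness of $B$ satisfies*
$$k(M_B)\le k(\bar M)-\frac\epsilon2\,\frac{(k_1+k_2-k_3)^2}{\alpha^2+C\alpha(\alpha-k_1+\epsilon)} .\tag{6}$$

## V. Correlation length

We now show that a bound on the stiffness at one scale gives a gap.

**Proposition 6.** *There is an absolute constant $C_1$ such that the following holds for large $\rho$. Suppose that typically $k(M_b)\le w\le2$ for cells of side $r$, and that $\log(R_*/r)\ge C_1\rho w+\rho^{2/3}$. Then $T\le1-1/(3R_*)$ on the orthogonal complement of the singlets.*

*Proof.* **Step 1: the stiffness becomes small.** The patch averages are positive with trace at most $2w$, so Lemma 5 applies with $\alpha\approx2w$. Take $\epsilon=\max(w,\rho^{-1/2})$, and label the axes so that $k_3$ is smallest. Then $k_1+k_2-k_3\ge k(\bar M)/3$, and Eq. (6) gives
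$$k(M_B)\le k(\bar M)-c\,k(\bar M)^2/w\le(1-c)w .$$
After $O(\log\rho)$ iterations, the patch averages are at most $\rho^{-11}$. The logarithm of the cell size has grown by at most $C_1\rho w+O(\sqrt\rho\log\rho)$. The final cells, which we use from now on, have side at most $R_*/\Lambda^2$.

**Step 2: local charges are small at low energy.** Let $\mathcal E_+$ be the action of the upper half-plane, with half weight on the bonds of row 0. For a finitely supported profile $a_x\in\mathbb R^3$ on row 0, define
$$(U_tF)(u)=F(e^{ta\cdot L}u)\,e^{\mathcal E_+(u)-\mathcal E_+(e^{ta\cdot L}u)} .$$
By the Gibbs property, $U_t$ is unitary, and it is unchanged if $a$ is extended to finitely many sites above row 0. Its antisymmetric generator $Q(a)$ obeys the current algebra
$$[Q(a),Q(a')]=\pm Q(a\times a'),\tag{7}$$
whose sign plays no role. The product of any such rotation with $T$ depends smoothly on the rotation in operator norm. All products of charges are therefore defined on the range of $T$.

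Let $\mathcal A(\ell)$ be the set of profiles supported in an interval of length $\ell$, with $|\nabla^na|\le\ell^{-n}$ for $n=0,1,2$. Take $a\in\mathcal A(R_*)$, centered at the origin, and extend it smoothly upward so that it vanishes at height $R_*/2$. Let $A=\nabla a$ on the bonds owned by the upper cells. Then $Q(a)T^{R_*}=-\hat V$, where $V$ is $J(A)$ minus half the current in row 0. Hence
$$\|Q(a)T^{R_*}\|^2\le N(|V\,\theta V|)\le N(V^2).$$

By Eq. (2), the row current contributes at most $C\rho/R_*$. The twist $A$ is constant on patches up to $C/(\Lambda R_*)$. Step 1 and Taylor expansion therefore give, typically,
$$F(\pm\rho^5A)-F(0)\le\pm\rho^5J(A)+C .$$
Lemma 2 and the inequality $x^2\le e^x+e^{-x}$ now yield $N(J(A)^2)\le C\rho^{-10}$. Thus
$$\|Q(a)T^{R_*}\|\le C\rho^{-5}\qquad(a\in\mathcal A(R_*)).\tag{8}$$

**Step 3: slowly varying charges almost conserve energy.** Let $a\in\mathcal A(\ell)$. The operator $T_t=U_t^*TU_t$ is the transfer matrix with its two half-weighted rows twisted. Its second derivative at $t=0$ is the operator of a variable $\mathcal J(A)^2+O(\rho/\ell)$ with $\|A\|^2\le C/\ell$. By Eq. (2) and the group property, $\|T_t''\|\le C\rho/\ell$ for all $t$.

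For a unit vector $\chi$, the function $f(t)=\langle\chi,(1-T_t)\chi\rangle$ is nonnegative. Taylor's formula then gives $f'(0)^2\le C\rho f(0)/\ell$. With $\sigma=1/R_*$, this implies
$$\pm T_0'\le C\sqrt{\rho/(\sigma\ell)}\,(1-T+\sigma).$$
For $\mathcal R=\sigma(1-T+\sigma)^{-1}$ we conclude that
$$\|[Q(a),\mathcal R]\|\le C\sqrt{\rho/(\sigma\ell)} .\tag{9}$$

**Step 4: the current algebra propagates smallness.** Put $\ell_j=2^j\rho^2R_*$. Choose $\vartheta_j$ increasing from $\vartheta_0=1/2$ to the limit $3/4$, with $\vartheta_{j+1}-\vartheta_j=c2^{-j/4}$. Let $P_j$ be the spectral projection onto $\mathcal R\ge\vartheta_j$, and set
$$q_j=\sup_{a\in\mathcal A(\ell_j)}\|Q(a)P_j\| .$$
A profile in $\mathcal A(\ell_0)$ splits into $O(\rho^2)$ profiles in $\mathcal A(R_*)$. Since $T^{R_*}\ge1/4$ on the range of $P_0$, Eq. (8) gives $q_0\le C\rho^{-3}$.

Every $a\in\mathcal A(\ell_{j+1})$ is a sum of boundedly many products $a'\times a''$ with $a',a''\in\mathcal A(\ell_j)$. To see this, use a partition of unity and write $fe_3=(fe_1)\times(\tilde fe_2)$, with $\tilde f=1$ on the support of $f$. Equation (7) then gives $\|P_jQ(a)P_j\|\le Cq_j^2$.

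For the remaining block $Y=(1-P_j)Q(a)P_{j+1}$ we use the Davis–Kahan inequality [17]. It states that $\|Y\|\le\|D_1Y-YD_2\|/\gamma$ for self-adjoint $D_1,D_2$ with $D_1\le\vartheta$ and $D_2\ge\vartheta+\gamma$. Together with Eq. (9), this gives
$$q_{j+1}\le Cq_j^2+C\rho^{-1/2}2^{-j/4}.$$
Hence $q_j\to0$.

Let $P$ project onto $1-T\le\sigma/3$, so that $P\le P_j$ and $P\Omega=\Omega$. Let $V$ be a smooth local function. Choose $a_j\in\mathcal A(\ell_j)$ equal to a fixed small vector $e$ on the horizontal extent of $V$. Extending $a_j$ constantly through the slab of $V$ gives
$$Q(a_j)\hat V\Omega=\widehat{\partial_eV}\,\Omega+\hat VQ(a_j)\Omega+O_V\big(\sqrt{\rho/\ell_j}\big),$$
where $\partial_e$ generates global rotations and the error consists of row currents. Applying $P$ and letting $j\to\infty$ gives $P\widehat{\partial_eV}\,\Omega=0$. These vectors span a dense subspace of the complement of the singlets. ∎

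*Proof of part (a) of the theorem.* The twist bounds of Lemma 2, Lemmas 4 and 5, and Proposition 6 use $\rho$ only as a normalization and as an upper bound on the coupling. We may therefore replace $\rho$ by the maximum of the coupling and a large constant. By Eq. (3), Proposition 6 applies with $r=1$ and $w=2$. ∎

## VI. Order parameter and scaling

The sharp exponent requires the exact flow until the stiffness has almost run out. Fix a small $\delta>0$, and put
$$w_i=1-i\epsilon,\qquad m_i=w_i^{\lambda/2}.$$
Constants in this section may depend on $\delta$, but not on $\epsilon$ or $\rho$.

**Proposition 7.** *For small $\epsilon$, then large $\rho$, and all $i$ with $w_i\ge\delta$, typically*
$$\operatorname{dist}(X_i,m_i\mathcal M)\le C\epsilon,\qquad k(M_i)\le2w_i+C\epsilon ,$$
*where $M_i$ is the stiffness of a cell of level $i$.*

We first show that averaging lowers the largest eigenvalue of an anisotropic matrix. Consider one of the spaces $\mathbb R^3$, $\mathbb R^3\otimes\mathbb R^2$ and $\mathbb R^5$. Let $\Pi$ project onto the vectors that are odd under rotation by $\pi$ about $e_3$. The generators $L_1,L_2$ exchange the ranges of $\Pi$ and $\Pi^\perp$. Since $L_3^2=-1$ on the range of $\Pi$,
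$$\sum_{c=1,2}|L_c\Pi v|^2=\kappa|\Pi v|^2,$$
with $\kappa=1,1,5$ respectively.

**Lemma 8.** *In the setting of Lemma 5(a), let $O$ be a symmetric matrix on one of these spaces, with $0\le O\le\gamma$ typically. Let $\alpha$ and $\gamma$ be of order one and $\epsilon$ fixed. Suppose that $\Pi\bar O\Pi=\gamma\Pi+O(d)$ and $\Pi^\perp\bar O\Pi^\perp=O(d)$ for a small $d$. Then*
$$\bar O\le\gamma(1-\kappa\epsilon/\alpha)+C\epsilon d+o(1).$$

*Proof.* By positivity, the off-diagonal part $E$ of $\bar O$ is $O(\sqrt d)$. A top unit eigenvector $v$ therefore has $\Pi^\perp v=O(\sqrt d)$. Since $(\gamma-O)^2\le\gamma(\gamma-O)$, Eq. (5) applied to the components of $\Pi^\perp Ov$ gives
$$\gamma\,v\cdot(\gamma-\bar O)v\ge\frac\epsilon\alpha\sum_{c=1,2}\big|\Pi^\perp[L_c,\bar O]v\big|^2-o(1).$$
The commutator $[L_c,E]$ is block diagonal, so $\Pi^\perp[L_c,E]v=O(d)$. Thus $\Pi^\perp[L_c,\bar O]v=\gamma L_c\Pi v+O(d)$, and the sum equals $\kappa\gamma^2+O(d)$. ∎

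*Proof of Proposition 7.* Define an equivariant quadratic map $\Phi$ as follows. For the Heisenberg model, $\Phi(Z)=|Z|^2-1$. For the RP² model, $\Phi(Z)=Y^2-Y$ with $Y=\sqrt2Z+\frac13$. On bounded sets, $|\Phi(Z)|$ is comparable to $\operatorname{dist}(Z,\mathcal M)$. Write the quadratic part of $\Phi$ as $\Phi_2(Z\otimes Z)$. For $B$ of level $i+1$ we have the exact identity
$$\langle\Phi(X_i/m_i)\rangle_B=\Phi(X_{i+1}/m_i)+\epsilon\,\Phi_2(\Gamma_i)/m_i^2 .\tag{10}$$

Put $d_i=C_0\epsilon(1+C_0\epsilon)^i$. We prove by induction that typically
$$|\Phi(X_j/m_j)|\le d_i\quad(j\le i),\tag{11}$$
$$M_i\le w_i+d_i,\qquad k(M_i)\le2w_i+d_i,\tag{12}$$
$$\Gamma_i\le m_i^2/w_i+d_i .\tag{13}$$
The constants below do not depend on $C_0$. We choose $C_0$ large, then $\epsilon$ so small that $d_i^2\le\epsilon$ for all $i$, and finally $\rho$ so large that all $o(1)$ errors are below $\epsilon^2$.

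**Initial level.** Equations (11) and (12) hold by Eq. (3). By Lemma 3(b) and Eq. (10), $X_1$ lies within $C\epsilon$ of a point of $\mathcal M$. Let $\Pi$ be the tangent projection there. Equation (5) gives $\Gamma_0\ge\Pi-C\epsilon$. Since $\operatorname{tr}\Gamma_0\le2+o(1)$, we obtain $\Gamma_0\le1+C\epsilon$.

Now assume Eqs. (11)–(13), write $d=d_i$, and let $B$ have level $i+1$. By Eq. (10), $X_{i+1}=m_iu_*+O(d)$ for some $u_*\in\mathcal M$. Take $e_3$ along the axis of $u_*$.

**Form of the stiffness.** Apply the second inequality in Eq. (5) to $X_i$, with $v=L_cu_*$ and $c=1,2$. Together with Eq. (13), it gives $k_1,k_2\ge w_i-Cd$. Equation (12) and positivity then force
$$\Pi\bar M\Pi=w_i\Pi+O(d),\qquad\Pi^\perp\bar M\Pi^\perp=O(d).\tag{14}$$

**Form of the fluctuations.** Let $n$ be a unit normal to $\mathcal M$ at $u_*$. For $j\le i$ put $h=(i+1-j)\epsilon$. Iterating Lemma 3(a) gives
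$$h\;n\cdot\Gamma_in\le\operatorname{Var}_B(n\cdot X_j)+o(1).$$
By Eq. (11), $X_j=m_ju'+O(d)$ with $u'\in\mathcal M$. Moreover,
$$|n\cdot(u'-u_*)|\le C|u'-u_*|^2\le C(|X_j-X_{i+1}|+d+h)^2 .$$
Lemma 3(c) therefore bounds the variance by $C(d^2+h^2)$.

If $(i+1)\epsilon\ge d$, choose $j$ so that $d\le h\le2d$. Otherwise take $j=0$. In that case $X_0\in\mathcal M$ exactly, and the bound improves to $C(d^4+h^2)\le Ch^2$. In both cases $n\cdot\Gamma_in\le Cd$.

With Eq. (13), this gives $\operatorname{tr}\Gamma_i\le2m_i^2/w_i+Cd$. On the other hand, Eq. (5) gives $\Gamma_i\ge(m_i^2/w_i)\Pi-Cd$. Hence
$$\Gamma_i=\frac1{w_i}\sum_cL_cX_{i+1}\otimes L_cX_{i+1}+O(d).\tag{15}$$

**Propagation of Eq. (11).** Put $Z=X_{i+1}/m_{i+1}$, and note that $m_{i+1}/m_i=1-\lambda\epsilon/(2w_i)+O(\epsilon^2)$. Inserting Eq. (15) in Eq. (10) yields
$$\langle\Phi(X_i/m_i)\rangle_B=\Phi(Z)+\frac\epsilon{2w_i}\sum_c\partial_t^2\Phi(e^{tL_c}Z)\big|_{t=0}+O(\epsilon d).$$
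By equivariance the sum is $O(|\Phi(Z)|)$. Thus $|\Phi(Z)|\le d(1+C\epsilon)$.

**Propagation of Eq. (12).** Apply Lemma 8 to the patch averages of $M_i$, with $\gamma\approx\alpha\approx w_i+d$ and $\kappa=1$. Equations (4) and (14) give
$$M_{i+1}\le\bar M\le w_{i+1}+d(1+C\epsilon).$$
Equations (6) and (14) give
$$k(M_{i+1})\le2w_i+d-\frac\epsilon2\,\frac{(2w_i-Cd)^2}{w_i^2+Cd}\le2w_{i+1}+d(1+C\epsilon).$$

**Propagation of Eq. (13).** Let $B'$ have level $i+2$. By Lemma 3(a), $X_{i+1}$ has variance $O(\epsilon)$ in $B'$. Equations (10) and (15) then show that $\langle\Gamma_i\rangle_{B'}=(m_i^2/w_i)\Pi+O(d)$ in a suitable frame.

Apply Lemma 8 to $O=\Gamma_i$, with $\gamma=m_i^2/w_i+d$, $\alpha=w_i+O(d)$ and $\kappa=\lambda-1$. Since $m_i^2/w_i=w_i^{\lambda-1}$,
$$\Gamma_{i+1}\le\langle\Gamma_i\rangle_{B'}+o(1)\le w_{i+1}^{\lambda-1}+d(1+C\epsilon).$$
This closes the induction, and $d_i\le C_0e^{C_0}\epsilon$. ∎

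*Proof of parts (b) and (c) of the theorem.* Let $\bar u$ be the mean over a cell of level $i\ge1$. Proposition 7 and Lemma 3(d) give
$$\langle|\bar u|^2\rangle/|u|^2=w_i^\lambda+O(\epsilon).$$
The spectral representation gives
$$G(\Lambda r_i)-o(1)\le\langle|\bar u|^2\rangle/|u|^2\le G(r_i/\Lambda)+o(1).$$
For the upper bound, the normalized correlation of two sites $n$ rows apart is at most $G(n)$. For the lower bound, $G(\Lambda r_i)$ is at most $o(1)$ plus the spectral weight of $1-T\le1/(r_i\sqrt\Lambda)$. By Eq. (1), all shifts within the cell act as $1+o(1)$ on this part of the spectrum, and the remainder contributes nonnegatively.

Since $G$ is decreasing, part (c) follows on letting $\rho\to\infty$, then $\epsilon\to0$, then $\delta\to0$. Together with $G(n)\le e^{-n/\xi}$, it gives $\log\xi\ge(2\pi-o(1))\rho$.

At the last level with $w_i\ge\delta$, we have $\log r_i\le2\pi\rho$ and typically $k(M_i)\le3\delta$. Proposition 6 applies with $\log R_*=(2\pi+4C_1\delta)\rho+O(1)$, and gives $\xi\le3R_*$. Since $\delta$ is arbitrary, part (b) follows. ∎

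## VII. Discussion and outlook

We have proved that the RP² model has a finite nematic correlation length at every temperature, as the tensor-network data of Ref. [4] suggested. At low temperature, its pseudo-critical region follows the same leading flow as the Heisenberg model. Uniformly in the distance,
$$G_{\mathrm{RP}^2,\beta}(n)=G_{\mathrm{Heis},2\beta}(n)^3+o(1).$$
The limiting curve has logarithmic slope $-6/(4\pi\beta-\log n)$. This slope is small and varies slowly, so the curve resembles quasi-long-range order over many decades.

The theorem concerns free-boundary states and nonzero spin. It does not exclude a transition visible only in the singlet sector, and it does not explain the abruptness of the crossover near temperature $0.34$. It also leaves open the prefactor of $\xi$ and the equality of the two continuum limits.

It would be interesting to derive the entanglement scaling of the fixed point from the flow of Sec. VI. This could decide whether the effective central charge near $1.8$ reported in Ref. [4] is the value 2 reduced by logarithmic corrections.

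## Appendix A: Framework

### 1. Transfer matrix

Here the coupling is fixed, and constants may depend on it. Let $T_n\ge0$ be the symmetric transfer matrix of a row of $2n+1$ sites. The free partition function of $j+1$ rows is $Z_j=\langle v,T_n^jv\rangle$, where $v$ is the half-weight of a row.

Bond weights lie in $[e^{-2\rho},1]$, so cutting bonds increases the partition function. Hence $\|T_n\|^{j+1}\le Z_j$. Now normalize $\|T_n\|=1$. Then $\log Z_j$ is convex and decreasing in the real variable $j$, with values in $[-Cn,0]$. Its slope is therefore bounded by $C$ for $j\ge n$.

For a local observable $V$ of height $h$, with finite-volume operator $\hat V_n$, put
$$f_n(z)=\langle v,T_n^{\,n-h/2+z}\,\hat V_n\,T_n^{\,n-h/2-z}v\rangle/Z_{2n}.$$
The Schwarz inequality gives $|f_n(z)|\le C_Ve^{C|\operatorname{Re}z|}$ for $|\operatorname{Re}z|\le n/4$. At $z\in h/2+\mathbb Z$, the value $f_n(z)$ is the expectation of a vertical translate of $V$.

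Any limit $f$ is thus entire, of exponential type, and bounded both on $h/2+\mathbb Z$ and on the imaginary axis. Cartwright's theorem states that an entire function of exponential type, of type less than $\pi$ along the imaginary axis and bounded on the integers, is bounded on the real axis [18]. The Phragmén–Lindelöf principle in each quadrant then makes $f$ bounded, hence constant.

This proves vertical translation invariance, and horizontal invariance follows by symmetry. Evaluating at $z=0$ also shows that $\hat V_n\ge0$ implies $\langle V\rangle\ge0$. Taking for $V$ the product of a function and its mirror image across the midline between two rows gives $T\ge0$.

### 2. Spectrum condition

Let $F$ be real, local and supported in the cone $y\ge|x|$. The normal operator $Y=TS$ is the shift by $(1,1)$, and $Y^*$ is the shift by $(-1,1)$.

The functions $F$ and $\theta F$ lie on opposite sides of the diagonal $x+y=0$. In the Hilbert space of that reflection, the shift by $(-1,1)$ is unitary. The shift by $(1,1)$ is a positive contraction, being the product of the shift by $(1,0)$ with its adjoint. So for every real polynomial $P$,
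$$\|P(Y)F\|^2\le\|F\|_\infty^2\sup_{[0,1]}|P|\,\sup_{|w|=1}|P| .$$
Applying this to powers of $P$ shows that every $w$ in the spectral support of $F$ satisfies
$$|P(w)|^2\le\sup_{[0,1]}|P|\,\sup_{|w'|=1}|P| .\tag{A1}$$

The inequality extends to uniform limits of real polynomials on the closed disc. For $\eta>0$ take
$$P(w)=(1-w)\prod_{j\ge1}\frac{w_j-w}{1-w_jw},\qquad w_j=\tanh^2\frac{(j-\frac12)\eta}2 .$$
Write $\sqrt w=\tanh(\zeta/2)$ with $|\operatorname{Im}\zeta|\le\pi/2$. The product has modulus $\prod_{j\in\mathbb Z+1/2}|\tanh\frac{\zeta-j\eta}2|$. For $w\notin[0,1]$, as $\eta\to0$,
$$\eta\log|P(w)|\to\int\log\Big|\tanh\frac{\zeta-x}2\Big|\,dx=-\pi\Big(\frac\pi2-|\operatorname{Im}\zeta|\Big).$$
On $[0,1]$ the same Riemann sums are uniformly at most $-\pi^2/2+o(1)$. On the circle, $|P|\le2$.

Equation (A1) therefore forces $|\operatorname{Im}\zeta|\le\pi/4$, which is equivalent to $2|\operatorname{Im}\sqrt w|\le1-|w|$. This also holds on $[0,1]$. For $w=te^{ip}$ it reads $(1-t)^2\ge t(2-2\cos p)$. Every local vector is moved into the cone by a power of $T$, and Eq. (1) is trivial on $\ker T$. This completes the proof of Lemma 1.

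### 3. The norm $N$

Let $V_1=V$, and let $V_{j+1}$ be the mirror image of $V_j$ in the top row of its slab. For local $F$,
$$\langle F,(\hat V\hat V^*)^nF\rangle\le\|F\|_\infty^2\langle|V_1\cdots V_{2n}|\rangle,$$
with equality if $F=1$ and $V\ge0$. Iterating the Schwarz inequality gives $\|\hat V\|\le N(|V|)$ and
$$N(V)=\lim_n\langle V_1\cdots V_{2n}\rangle^{1/2n}\qquad(V\ge0).\tag{A2}$$
This proves monotonicity. The other properties listed in Sec. III follow from the definition and the Gibbs property.

Let $N'$ and $N''$ be the analogous norms for the slabs $|x|\le R_*$ and $|x+y|\le2R_*$. Suppose that $0\le V\le1$ is supported in $[-R_*,R_*]^2$. Drop every second factor in Eq. (A2). The remaining translates of $V$ lie in stacked diagonal slabs, so $N(V)^2\le N''(V)$. The same argument for the diagonal chain gives $N''(V)^2\le N'(V)$. Thus
$$N(V)\le N'(V)^{1/4}.\tag{A3}$$

*Proof of Lemma 2.* Expand a twisted free-boundary partition function in powers of $\beta$. The spin integrals pair indices with positive coefficients. Each closed loop contributes the trace of a $3\times3$ orthogonal matrix, which has modulus at most its untwisted value 3. Hence $\langle e^{-\mathcal W(A)}\rangle\le1$. Since $|\mathcal W(A)-\mathcal J(A)|\le C\rho\|A\|^2$, we also get $\langle e^{\mathcal J(A)}\rangle\le e^{C\rho\|A\|^2}$.

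The bound for $h$ is Gaussian domination [15]. Let $T_h$ be the transfer matrix with $\nabla u$ replaced by $\nabla u-h$ on its vertical bonds. In finite volume, Fourier transformation of the Gaussian kernel gives
$$2\operatorname{Re}\langle\chi,T_h\chi'\rangle\le\langle\chi,T\chi\rangle+\langle\chi',T\chi'\rangle .$$
By the last paragraph of App. A1, this inequality passes to infinite volume, so $\|T_h\|\le1$. Thus $\langle e^{\rho\sum h\cdot\nabla u}\rangle\le e^{\rho\|h\|^2/2}$ for vertical $h$. Symmetry and the Schwarz inequality cover general $h$.

Applying these three bounds to the chains in Eq. (A2) proves the lemma. ∎

### 4. Block averages and correlation functions

We now prove Lemma 3. Let $K_t(z)=e^{-|z|^2/4t}/(4\pi t)$. All Gaussian kernels are cut off at $|z|=\rho\sqrt t$, with error $O(e^{-c\rho^2})$. In a cell $B$ of side $R$, put $t_0=\Lambda^2$, put $t_i=r_i^2$ at intermediate levels, and use $t_i=(R/\Lambda)^2$ at the level of $B$ itself.

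**Change of averaging kernel.** Let $x$ lie in a cell of level $i$. Consider the mean of $u$ over the cell, its mean over the boundary, and $K_{t_i}*u(x)$. Any two of these differ by a sum $\sum h\cdot\nabla u$ with $\|h\|^2\le C\log\Lambda$, which is the energy of a unit flow across a range of scales of ratio $\Lambda$. By Eq. (2) they typically agree to within $\rho^{-1/10}$.

The boundary mean is fixed by the conditioning, so $X_i$ also agrees with all three up to $o(1)$. This proves (d).

**Large deviations.** Let $|V|\le1$ have range $\ell\le\rho R/\Lambda$, and put $s=\rho^{-3}$. Suppose that
$$N(1+sV)\le1+sa+Cs^2\tag{A4}$$
in a slab of height $C\rho\ell/s^2$. Stack $n=\lceil\rho/s^2\rceil$ translates of $V$, whose total height is at most $C\rho^{15}R/\Lambda$. Since $e^{sV}\le(1+sV)e^{s^2}$, submultiplicativity gives $N(e^{s\sum V})\le e^{nsa+C\rho}$.

By convexity, the same bound holds when the exponent is averaged over positions in $B$. Markov's inequality shows that the mean of $V$ over $B$ is typically at most $a+Cs$.

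Take $V$ proportional to $|K_{t_j}*u-K_{t_i}*u|^4$. The difference is a sum $\sum h\cdot\nabla u$ with $\|h\|^2\le C\rho(i-j)\epsilon$. Equation (2) gives $N(V)\le C(i-j)^2\epsilon^2$, and (c) follows.

**Monotonicity of the flux.** Let $O=v\cdot u$ for a unit vector $v$, and define
$$\mathcal C(z)=R^{-2}\sum_{x\in B}O_xO_{x+z},\qquad I(t)=-\sum_ze^{-|z|^2/4t}\Delta\mathcal C(z),$$
where $\Delta$ is the lattice Laplacian. We claim that typically
$$I(t')\le I(t)+C\rho^{-2}\qquad\big(0\le t\le t',\ \ \Lambda^2\le t'\le(R/\Lambda)^2\big).\tag{A5}$$
The difference $I(t')-I(t)$ equals $-\sum_z(g_1+g_2)\Delta\mathcal C$, where
$$g_\mu(z)=\int_t^{t'}\frac{z_\mu^2}{4\tau^2}e^{-|z|^2/4\tau}\,d\tau,\qquad\sum_z|\Delta g_\mu(z)|\le C\rho .$$

For the second term, set $V=-(C\rho)^{-1}\sum_z\Delta g_2(z)\,O_0O_z$, with range $\ell$. Let $P$ project onto $1-T\le s^2/\ell$. By Eq. (1), all shifts of length $O(\ell)$ act as $1+O(s^2)$ on the range of $P$. For a unit vector $\chi$ in this range,
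$$\operatorname{Re}\langle\chi,\widehat{O_0O_z}\,\chi\rangle=\int y^{|z_2|}\cos(pz_1)\,d\nu(y,p)+O(s^2),$$
where $\nu$ is the joint spectral measure of $(T,S)$ in $O_0\chi$.

For $z_2\ne0$, the lattice Laplacian of the integrand is
$$y^{|z_2|-1}\big[(1-y)^2-y(2-2\cos p)\big]\cos(pz_1),$$
and the bracket is nonnegative by Eq. (1). The function $g_2$ vanishes at $z_2=0$ and has a nonnegative Fourier transform in $z_1$. Summation by parts therefore gives $\operatorname{Re}\langle\chi,\hat V\chi\rangle\le Cs^2$.

It follows that $\|P\,\widehat{(1+sV)}\,P\|\le1+Cs^2$. Adding $\rho\ell/s^2$ empty rows on each side suppresses $1-P$ by $e^{-\rho}$. Thus Eq. (A4) holds with $a=0$, which bounds the $g_2$ term. The $g_1$ term obeys the same bound in the norm $N'$, and Eq. (A3) transfers it to $N$. This proves Eq. (A5).

Now put $f(t)=\sum_zK_t(z)\mathcal C(z)$. The heat equation gives
$$-4\pi tf'(t)=I(t)+O(1/t),$$
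where the error comes from replacing the continuum Laplacian by $\Delta$. By the change of kernel above, $\langle f(t_i)\rangle_B=\langle(v\cdot X_i)^2\rangle_B+o(1)$. Consecutive values of $\log t_i$ differ by $4\pi\rho\epsilon+O(\log\Lambda)$. Integrating Eq. (A5) over two consecutive intervals proves (a).

**Equipartition.** Equation (A5) with $t=0$ gives
$$\operatorname{tr}\Gamma_0\le\rho\,\Big\langle\sum_{\mu=1,2}|\nabla_\mu u|^2\Big\rangle_B+o(1).$$
It remains to bound the right-hand side by $2+o(1)$.

Let $\mathfrak f(\rho)$ be the infinite-volume limit of $R^{-2}\log Z$. Then $\mathfrak f(\rho)+\log\rho$ converges as $\rho\to\infty$. To see this, use squares of side $n=\lfloor\log\rho\rfloor$. For an upper bound, cut the bonds between the squares. For a lower bound, confine their boundary spins to within $\rho^{-1/2}$ of a fixed point.

In either case, configurations of a square with some $|\nabla u|>\rho^{-2/5}$ are negligible, and on the others the action is Gaussian up to $o(1)$. The Neumann and Dirichlet determinants have the same limit per site. The boundary and zero-mode contributions are $O(n+\log\rho)=o(n^2)$. This proves the convergence.

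For arbitrary boundary spins, $\log Z_B=R^2\mathfrak f(\rho)+O(\rho R)$. Convexity in the coupling then gives, for each fixed $\eta\in(0,1)$,
$$\frac\rho2\Big\langle\sum_\mu|\nabla_\mu u|^2\Big\rangle_B\le\frac{\mathfrak f((1-\eta)\rho)-\mathfrak f(\rho)}\eta+o(1)=-\frac{\log(1-\eta)}\eta+o(1).$$
Letting $\eta\to0$ proves (b). ∎

## Appendix B: Ward identities

Here we prove Lemma 5. Given the boundary of $B$, the spins on the boundaries of its subcells have density proportional to $e^{-F(0)}$.

Let $\partial_a$ generate the rotations $u_x\mapsto e^{ta_x\cdot L}u_x$. Such a rotation changes a twist at the rate $\nabla a+A\times a+O(|A|^2|\nabla a|)$, where $a$ is averaged over the endpoints of each bond. Differentiating in $A$ gives $\partial_aF=J(\nabla a)$ and
$$\partial_aJ(A)=H(A,\nabla a)+J(A\times a),\tag{B1}$$
$$\partial_aH(A,A')=H(A\times a,A')+H(A,A'\times a)+\text{remainder}.\tag{B2}$$
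On each cell, the remainder is a tame variable times $r^3\sup|A|\,\sup|A'|\,\sup|\nabla a|$. If $a$ vanishes on the boundary of $B$, integration by parts gives
$$\langle\partial_aV\rangle_B=\langle V\,J(\nabla a)\rangle_B .\tag{B3}$$

### 1. Test functions

Put $\ell_-=\Lambda^2r$ and $\ell_+=R/\Lambda$. Let $\omega_\pm$ be rescalings of fixed smooth radial probability densities. We take $\omega_-$ supported in $\ell_-/2<|x|<\ell_-$, and $\omega_+$ supported in $|x|<\ell_+$ with nonnegative Fourier transform.

Let $\psi$ be the compactly supported solution of $-\nabla^2\psi=\omega_--\omega_+$ on $\mathbb R^2$. It is constant on $|x|<\ell_-/2$. With $g=\int|\nabla\psi|^2$,
$$g=\rho\epsilon(1+o(1)),\qquad\psi(0)=g+O(1),\qquad|p|^2|\hat\psi(p)|\le1+o(1).\tag{B4}$$
The last bound holds because at each $p$, either $\hat\omega_-=1+o(1)$ or $\hat\omega_+=o(1)$.

For $n\ge1$, the derivative $\nabla^n\psi$ is bounded by a constant times the envelope
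$$E_n(x)=(|x|+\ell_-)^{-n}\,1_{|x|\le2\ell_+},$$
and it varies by at most $CE_n/\Lambda$ on a patch. The function $\psi$ itself varies by at most $C/\Lambda$. Also
$$\|\psi\|_\infty+\|E_1\|_2^2+\|E_2\|_1\le C\rho .\tag{B5}$$

Let $M(x)$ be the patch average of the stiffness. For twists built from $\psi$ we make the replacement
$$H(A,A')\longrightarrow\rho\int A(x)\cdot M(x)A'(x)\,dx .\tag{B6}$$
The error on each cell is a tame variable times $r^2/\Lambda$ times the product of the envelopes. By Eq. (B5) and Young's convolution inequality, these errors contribute $\approx0$ per unit area to each integral below. The same is true of the remainder in Eq. (B2), since $r|\nabla\psi|\le C/\Lambda^2$.

Write $\psi_z=\psi(\cdot-z)$. Integrals over $z$ run over the points of $B$ at distance more than $2\ell_+$ from its boundary. The boundary layer has relative area $O(1/\Lambda)$ and also contributes $\approx0$.

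### 2. Fluctuations

Put $\phi^c_z=J(e_c\nabla\psi_z)$, which has mean zero. Let $O$ belong to the cell or patch containing $z$. The profile $e_c\psi_z$ rotates this region rigidly. Averaging Eq. (B3) over $z$, and using $\int\partial_\mu\psi\,\partial_\nu\psi=\frac g2\delta_{\mu\nu}$, we obtain
$$\langle O\phi^c\rangle_B\approx\psi(0)L_c\bar O,\qquad\langle(\phi^c)^2\rangle_B\approx\rho g\,k_c .\tag{B7}$$
The second identity holds for every axis, so the covariance matrix of $(\phi^1,\phi^2,\phi^3)$ is at most $\rho g\alpha$. The Schwarz inequality and Eq. (B4) give both bounds in Eq. (5).

### 3. Decrease of the stiffness

For $\mu=1,2$, let $A_\mu$ be the constant twist $e_3$ on the bonds of direction $\mu$. Put
$$a_z=e_1\partial_\mu\psi_z,\qquad b_z=e_2\psi_z,\qquad\phi_z=J(\nabla b_z),$$
and define
$$W_\mu=\int\big(\phi_zJ(\nabla a_z)-\partial_{a_z}\phi_z\big)\,dz .$$
By Eq. (B3),
$$\langle VW_\mu\rangle_B=\int\langle\phi_z\,\partial_{a_z}V\rangle_B\,dz=\int\langle\partial_{b_z}\partial_{a_z}V\rangle_B\,dz .\tag{B8}$$
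In particular $W_\mu$ has mean zero. We bound $\operatorname{Var}_BJ(A_\mu)$ from below by projecting onto $W_\mu$.

**The covariance.** Apply Eqs. (B1) and (B2), and note that $(A_\mu\times a_z)\times b_z=0$. Up to the remainder,
$$\partial_{b_z}\partial_{a_z}J(A_\mu)=H(A_\mu\times b_z,\nabla a_z)+H(A_\mu\times a_z,\nabla b_z)+H(A_\mu,\nabla a_z\times b_z).$$
Use Eq. (B6) and integrate by parts in $z$. Per unit area, the three terms give $\frac12\rho g$ times $\bar M^{11}_{\mu\mu}$, $\bar M^{22}_{\mu\mu}$ and $-\bar M^{33}_{\mu\mu}$ respectively. Hence
$$R^{-2}\sum_\mu\langle J(A_\mu)W_\mu\rangle_B\approx\rho g\,(k_1+k_2-k_3).\tag{B9}$$

**The variance.** The derivatives $\partial_{a_z}$ commute, since they share an axis. Take $V=W_\mu$ in Eq. (B8) and integrate by parts once more. With $v_\mu=\int\phi_z\,\partial_\mu\psi_z\,dz$, this gives
$$\langle W_\mu^2\rangle_B=\langle H(e_1\nabla v_\mu,e_1\nabla v_\mu)\rangle_B+\iint\langle\partial_{a_z}\phi_{z'}\;\partial_{a_{z'}}\phi_z\rangle_B\,dz\,dz' .$$
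By Eq. (B4), $\sum_\mu\|\nabla v_\mu\|_2^2\le(1+o(1))\int\phi_z^2\,dz$. By Eq. (B7), the first term summed over $\mu$ is therefore at most $(1+o(1))R^2\rho^2\alpha^2g$.

The second term is at most $\iint\langle(\partial_{a_z}\phi_{z'})^2\rangle_B\,dz\,dz'$, where
$$\partial_{a_z}\phi_{z'}=H(e_2\nabla\psi_{z'},e_1\nabla\partial_\mu\psi_z)-J(e_3\,\partial_\mu\psi_z\nabla\psi_{z'}).$$
We estimate the two parts separately.

Convolution with $\nabla\partial_\mu\psi$ is bounded on $L^2$ by Eq. (B4). The $H$ part thus contributes at most $C\rho^2g\int\langle|M^{21}(x)|^2\rangle_B\,dx$. Since $0\le M\le\alpha$, we have $(\alpha-M)^2\le\alpha(\alpha-M)$. Taking the trace of the 11 block gives $|M^{21}|^2\le2\alpha(\alpha-k_1(M))$. The contribution is therefore at most $CR^2\rho^2g\,\alpha(\alpha-k_1)$.

For the $J$ part, fix $z-z'$ and group the positions $z'$ into cosets of $5\ell_+\mathbb Z^2$. Each group consists of at least $\Lambda$ twists on disjoint sets of cells. We normalize them by the $L^2$ norm of their envelope and apply Lemma 4. On average, it bounds $J^2$ by $\rho\alpha\|\partial_\mu\psi_z\nabla\psi_{z'}\|_2^2$. After integration over $z$ and $z'$, the contribution is at most $CR^2\rho\alpha g^2$.

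Altogether,
$$R^{-2}\sum_\mu\langle W_\mu^2\rangle_B\le(1+o(1))\,\rho^2g\,\big[\alpha^2+C\alpha(\alpha-k_1+\epsilon)\big].\tag{B10}$$
Finally, Eq. (4) and the Schwarz inequality give
$$k(\bar M)-k(M_B)\ge\frac1{2\rho R^2}\sum_\mu\operatorname{Var}_BJ(A_\mu)\ge\frac{\big(\sum_\mu\langle J(A_\mu)W_\mu\rangle_B\big)^2}{2\rho R^2\sum_\mu\langle W_\mu^2\rangle_B}.$$
Inserting Eqs. (B9) and (B10) proves Eq. (6). ∎
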